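# Nonlinear stability of isotropic galaxies with a central black hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the gravitational Vlasov–Poisson system coupled to a point mass which moves freely in the field of the stars. We prove that every spherical steady state of finite mass and energy whose distribution function is a nonincreasing function of the particle energy is nonlinearly stable, and that the point mass stays at its center. The perturbations need no symmetry, the ratio of the point mass $M_c$ to the stellar mass $M$ is arbitrary, and unbounded distributions such as the Bahcall–Wolf cusp are included. The proof rests on a global energy inequality with the explicit constant $M_c/(3M)$, which is optimal up to a numerical factor. Each rearrangement class in the energy space contains exactly one such steady state, and all data in this space launch global weak solutions to which the result applies.

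## 1 Introduction

Most large galaxies contain a massive black hole, surrounded by a dense cusp of stars. Nothing holds the black hole in place except the attraction of these stars. It is therefore natural to ask whether the configuration is stable, or whether a small disturbance can grow into a lopsided motion of the black hole and the galaxy against each other; cf. [3, 19, 23].

In the Newtonian, collisionless description the stars have a phase space density $f=f(t,x,v)\ge0$, where $x,v\in\mathbb R^3$. The black hole is a point of mass $M_c>0$ with position $\xi(t)$ and velocity $\eta(t)$, and

$$\partial_t f+v\cdot\partial_x f-\partial_x\Phi\cdot\partial_v f=0,\qquad \Phi=U_f-\frac{M_c}{|x-\xi|},\tag{1.1}$$

$$U_f=-\rho_f*\frac1{|\cdot|},\qquad \rho_f=\int f\,dv,\tag{1.2}$$

$$\dot\xi=\eta,\qquad \dot\eta=-\nabla U_f(\xi).\tag{1.3}$$

The basic equilibria have the black hole at rest at the origin, a spherically symmetric stellar potential $U_0=U_{f_0}$, and

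$$f_0=\phi(E),\qquad E:=\tfrac12|v|^2+\Phi_0(x),\qquad \Phi_0:=U_0-\frac{M_c}{|x|},\tag{1.4}$$

with $\phi$ nonincreasing. Such states are necessarily singular. The particle energy is not bounded from below, the velocity support is unbounded, and the spatial density grows at least like $|x|^{-3/2}$ at the origin. In the cusp found by Bahcall and Wolf [1] it grows like $|x|^{-7/4}$, and $f_0$ itself is unbounded.

We prove that all states (1.4) of finite mass and energy are nonlinearly stable against general perturbations. The main step is an inequality for the total energy $\mathcal H$. If $f_0$ has mass $M$, then for every rearrangement $f$ of $f_0$ and all $\xi,\eta\in\mathbb R^3$,

$$\mathcal H(f,\xi,\eta)-\mathcal H(f_0,0,0)\ \ge\ \frac{M_c}2|\eta|^2+\frac{M_c}{3M}\,\frac1{8\pi}\,\|\nabla U_f-\nabla U_0(\cdot-\xi)\|_2^2 .\tag{1.5}$$

Here $f$ need not be close to $f_0$, and the constant does not depend on $\phi$. There is no infimum over translations, since the steady state is centered at the actual position of the black hole.

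To prove (1.5) we decompose $f$ into its level sets, or water bags, and regard each of them as a gas with adiabatic exponent $5/3$. Two observations are then combined. Firstly, the attraction of the black hole leaves enough room to move the field term in (1.5) to the left-hand side and still decrease that side by symmetrizing each water bag about $\xi$. This reduces the coercive estimate, with its constant, to the symmetric case. Secondly, the kinetic energy of a radially displaced water bag is at least that of a family of circular orbits which is displaced in the same way at fixed angular momenta. For these orbits the estimate is an explicit computation.

Section 2 introduces the energy space and collects estimates. In Section 3 we construct steady states by minimizing the energy under Casimir constraints. Section 4 contains the proof of (1.5), in a form which does not require $f$ to be a rearrangement of $f_0$. Stability is deduced in Section 5, and the solutions to which it applies are constructed in Section 6. We do not treat anisotropic states, or cusps of infinite energy.

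We end the introduction with a discussion of related work. For $M_c=0$, Guo and Rein [10] obtained stable isotropic states by minimizing the energy under a mass-Casimir constraint. We use their scheme of deriving stability from such a minimizing property, their expansion (2.5) of the energy, and their device of applying Riesz's inequality to pairs of slices of $f$. Still for $M_c=0$, Lemou, Méhats, and Raphaël [16] proved orbital stability of continuous, compactly supported, decreasing isotropic models. The rearrangement with respect to a particle energy in Lemma 3 is the one used there. Lemou [15] gave a quantitative version near the steady state, and our passage from the energy to the $L^1$ distance is a variant of his refined bathtub inequality. The use of monotone transport to estimate an internal energy is due to McCann [18]. Estimate (4.6) below can be viewed as a nonlinear counterpart of Antonov's inequality in the form of [12].

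For $M_c>0$ much less is known. On the linear level, Perez and Aly [21] allow for a fixed external potential, and Tremaine [23] studies lopsided modes of nearly Keplerian systems in the orbit-averaged approximation. The closest nonlinear result is that of Schulze [22]. He proves stability of certain anisotropic shells which stay away from a fixed point mass, against spherically symmetric perturbations only. For a fixed point mass see also [11] on linear damping and [6] on phase mixing. Kepka and Widmayer [13] treat small, spherically symmetric distributions on hyperbolic orbits, and [20] deals with the repulsive case. Global solutions in the attractive case are constructed in [5] in two dimensions and, in a weak sense, in [7]. To our knowledge, no bound state of (1.1)–(1.3) was previously known to be nonlinearly stable against non-symmetric perturbations.

## 2 Preliminaries

For a measurable function $f$ on $\mathbb R^6$ let $f^*$ denote the nonincreasing rearrangement of $|f|$ on $]0,\infty[$. We define

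$$\|f\|_{3,1}:=\int_0^\infty s^{-2/3}f^*(s)\,ds,\qquad \|f\|_X:=\iint(1+|v|^2)|f|\,dv\,dx+\|f\|_{3,1}.$$

The energy space $X$ consists of the functions with $\|f\|_X<\infty$, and $X_+$ is its nonnegative cone. We put

$$E_{\rm kin}(f):=\frac12\iint|v|^2f\,dv\,dx,\qquad D(f):=\frac12\iint\frac{\rho_f(x)\rho_f(y)}{|x-y|}\,dx\,dy=\frac1{8\pi}\|\nabla U_f\|_2^2,$$

$$\mathcal H(f,\xi,\eta):=E_{\rm kin}(f)+\frac{M_c}2|\eta|^2-D(f)+M_cU_f(\xi),\qquad \mathcal H(f):=\mathcal H(f,0,0).$$

For $f,g\ge0$ we write

$$f\prec g\quad\text{if}\quad\int_0^sf^*\le\int_0^sg^*\ \text{ for all } s>0 .$$

Equivalently, $\iint Q(f)\le\iint Q(g)$ for every convex, nondecreasing Casimir function $Q$ with $Q(0)=0$.

We recall from [2, Ch. 2] that

$$\iint|fw|\le\int_0^\infty f^*w^*,\qquad \int_0^sf^*=\sup_{|A|\le s}\iint_A|f| .\tag{2.1}$$

We also use Hardy's lemma: if $p,q\ge0$ satisfy $\int_0^sp\le\int_0^sq$ for all $s$, then $\int_0^\infty p\,u\le\int_0^\infty q\,u$ for every nonincreasing $u\ge0$.

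By (2.1) the set $\{f\prec g\}$ is convex and weakly closed in $L^1$. On this set $\|f\|_1\le\|g\|_1$ and $\|f\|_{3,1}\le\|g\|_{3,1}$. Moreover, for $f\prec g$, any $g_0,w\ge0$, and $t>0$,

$$\iint wf\le\int_0^\infty w^*g_0^*+\int_0^\infty w^*(g-g_0)^*,\tag{2.2}$$

$$\|f\|_{3,1}\le\int_0^ts^{-2/3}g^*(s)\,ds+t^{-2/3}\|f\|_1 .\tag{2.3}$$

We write $(\cdot)_\pm\ge 0$ for the positive and negative parts. For a potential $\Psi$ let $E_\Psi:=\frac12|v|^2+\Psi(x)$ and

$$a_\Psi(e):=|\{E_\Psi<e\}|=c_0\int(e-\Psi)_+^{3/2}dx,\qquad c_0:=\frac{8\sqrt2\,\pi}3 .$$

For $\Psi=-N/|x|$ and $e<0$ this equals $c_1N^3|e|^{-3/2}$, where $c_1:=2\sqrt2\,\pi^3/3$. Note that $9<c_1^{2/3}<10$.

**Lemma 1.** *(a) Let $\nu\ge0$ be a measure on $\mathbb R^3$ of mass at most $N$, let $\Psi\ge-\nu*\frac1{|\cdot|}$, and let $w:=(E_\Psi)_-$. Then*

$$a_\Psi(e)\le c_1N^3|e|^{-3/2}\ \text{ for } e<0,\qquad w^*(s)\le10N^2s^{-2/3}.$$

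*(b) For $f\in X$ we have $\sup|U_f|\le7\,E_{\rm kin}(|f|)^{1/2}\|f\|_{3,1}^{1/2}$.*

**Proof.** We may assume that $\nu$ has mass $N$. Then $\nu*\frac1{|\cdot|}$ is an average of translates of $N/|x|$. Since $t\mapsto(e+t)_+^{3/2}$ is convex, Jensen's inequality gives the bound on $a_\Psi$. The bound on $w^*$ follows because $|\{w>\tau\}|=a_\Psi(-\tau)$.

For (b) take $\Psi=-N/|x-y|$. Then $N/|x-y|\le\frac12|v|^2+w$, and (2.1) gives

$$N|U_f(y)|\le E_{\rm kin}(|f|)+10N^2\|f\|_{3,1}.$$

It remains to optimize in $N$. $\square$

Hence $\mathcal H$ is well defined, $f\mapsto\mathcal H(f)$ is continuous on $X$, and for $f,g\in X_+$ with $f\prec g$,

$$\mathcal H(f,\xi,\eta)\ge E_{\rm kin}(f)+\frac{M_c}2|\eta|^2-7\big(M_c+\|g\|_1\big)\|g\|_{3,1}^{1/2}E_{\rm kin}(f)^{1/2}.\tag{2.4}$$

For $f,g\in X$ and $\Psi=U_g-M_c/|x|$ we have the expansion

$$\mathcal H(f)-\mathcal H(g)=\iint E_\Psi\,(f-g)-D(f-g).\tag{2.5}$$

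Next we consider weak limits. Let $G_\epsilon(x):=(|x|^2+\epsilon^2)^{-1/2}$ for $\epsilon\ge0$, fix $\chi\in C_c(\mathbb R^6;\mathbb R^3)$, and define

$$U_f^\epsilon(y):=-\iint G_\epsilon(x-y)f\,dv\,dx,\qquad V_f^\epsilon(y):=\iint\nabla G_\epsilon(x-y)\cdot\chi\,f\,dv\,dx .$$

**Lemma 2.** *Let $g\in X_+$, $K>0$, and $\mathcal K:=\{f\prec g\mid E_{\rm kin}(f)\le K\}$.*

*(a) The integrals $U_f^\epsilon(y)$ and $V_f^\epsilon(y)$ converge absolutely and are bounded uniformly in $f\in\mathcal K$, $y$, and $\epsilon$.*

*(b) Every subset of $\mathcal K$ which is tight with respect to $x$ is relatively weakly compact in $L^1$.*

*(c) Let $f_j\in\mathcal K$, $f_j\rightharpoonup f$ in $L^1$, $0\le\epsilon_j\to0$, and $y_j\to y$. Then $f\in\mathcal K$,*

$$U_{f_j}^{\epsilon_j}(y_j)\to U_f^0(y),\qquad\int U_{f_j}^{\epsilon_j}\rho_{f_j}\to\int U_f^0\rho_f,$$

*and the same holds with $V$ in place of $U$.*

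**Proof.** We first show that the region $|x-y|<\sigma$ contributes to either integral an amount which tends to zero with $\sigma$, uniformly in $f,y,\epsilon$. Let $f_\sigma:=f\mathbf 1_{\{|x-y|<\sigma\}}$, and let $B_r$ be the ball of radius $r$ about the origin in $\mathbb R^3$. For any $p>0$,

$$\|f_\sigma\|_1\le\int_0^{|B_\sigma||B_p|}g^*+\frac{2K}{p^2}.$$

Thus $\|f_\sigma\|_1\to0$ uniformly, and by (2.3) also $\|f_\sigma\|_{3,1}\to0$ uniformly. Lemma 1 (b) gives the claim for $U$.

For $V$ choose $p$ such that $|v|<p$ on the support of $\chi$. The function $|x-y|^{-2}\mathbf 1_{\{|x-y|<\sigma,\,|v|<p\}}$ has the rearrangement $C_p\,s^{-2/3}\mathbf 1_{\{s<|B_\sigma||B_p|\}}$. By (2.1) and Hardy's lemma the contribution is at most $C\int_0^{|B_\sigma||B_p|}s^{-2/3}g^*\,ds$, which tends to zero.

On $|x-y|\ge\sigma$ the kernels are bounded, which proves (a). The set $\mathcal K$ is uniformly integrable by (2.1) and tight in $v$, so (b) is the Dunford–Pettis theorem.

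In (c), $f\in\mathcal K$ because $E_{\rm kin}$ is weakly lower semicontinuous. On $|x-y|\ge\sigma$ the kernels converge uniformly, which gives the convergence at the points $y_j$. In particular the functions converge pointwise and boundedly. Since $\rho_{f_j}\rightharpoonup\rho_f$ in $L^1$, the integrals converge by the theorems of Egorov and Dunford–Pettis. $\square$

**Lemma 3.** *Let $\Psi$ be as in Lemma 1 (a), and assume in addition that $\Psi\le-\mu/|x|$ for some $\mu>0$. Then $a_\Psi$ is an increasing homeomorphism of $]-\infty,0[$ onto $]0,\infty[$. For $g_0\in X_+$ define*

$$g_0^\Psi:=g_0^*(a_\Psi(E_\Psi))\ \text{ if } E_\Psi<0,\qquad g_0^\Psi:=0\ \text{ otherwise}.$$

*Then $g_0^\Psi\in X_+$ and $(g_0^\Psi)^*=g_0^*$. For $f,g\in X_+$ with $f\prec g$,*

$$\iint E_\Psi f\ \ge\ \iint E_\Psi\,g_0^\Psi-10N^2\|g-g_0\|_{3,1}.$$

**Proof.** The function $a_\Psi$ is continuous and strictly increasing, and it lies between $c_1\mu^3|e|^{-3/2}$ and $c_1N^3|e|^{-3/2}$. This proves the first assertion. Hence $a_\Psi\circ E_\Psi$ maps Lebesgue measure on $\{E_\Psi<0\}$ to Lebesgue measure on $]0,\infty[$.

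It follows that $(g_0^\Psi)^*=g_0^*$. With $w:=(E_\Psi)_-$ it also follows that $w^*=-a_\Psi^{-1}$ and

$$\iint E_\Psi\, g_0^\Psi=-\int_0^\infty w^*g_0^* .$$

On $\{E_\Psi<0\}$ we have $\frac12|v|^2\le-\Psi\le(E_{2\Psi})_-$. So $E_{\rm kin}(g_0^\Psi)\le40N^2\|g_0\|_{3,1}$ by Lemma 1 (a), and $g_0^\Psi\in X_+$. The inequality follows from $E_\Psi\ge-w$, (2.2), and Lemma 1 (a). $\square$

## 3 Existence of steady states

We call $f_0\in X_+\setminus\{0\}$ a *monotone steady state* if $\rho_0:=\rho_{f_0}$ is spherically symmetric and (1.4) holds a.e. with a nonincreasing function $\phi:\mathbb R\to[0,\infty[$. We assume no continuity or strict monotonicity of $\phi$, and the radius may be infinite.

**Theorem 1.** *For every $M_c>0$ and every $g\in X_+\setminus\{0\}$ there is a monotone steady state $f_0$ with $f_0^*=g^*$.*

**Remark.**

(a) Theorem 2 will show that $f_0$ is unique.

(b) Let $g^*(s)$ be of order $s^{-2p/3}$ as $s\to0$, where $0\le p<1/2$. Then $\phi(E)$ is of order $|E|^p$ as $E\to-\infty$, and $\rho_0$ is of order $|x|^{-3/2-p}$ near the origin. Thus all cusp slopes in $[3/2,2[$ occur. The Bahcall–Wolf law corresponds to $p=1/4$.

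(c) For a spherical state of the form (1.4), the condition $f_0\in X$ says only that mass and kinetic energy are finite; see (4.4).

**Proof of Theorem 1.** Let $M:=\|g\|_1$. We minimize $\mathcal H$ over

$$\mathcal F:=\{f\in X_+\mid f\prec g,\ \rho_f\text{ is spherically symmetric}\}.$$

By (2.4), a minimizing sequence $(f_j)$ has bounded kinetic energy. By Lemma 2 (b) and a diagonal argument there are a subsequence and $\bar f\in\mathcal F$ such that

$$f_j\mathbf 1_{\{|x|<R\}}\rightharpoonup\bar f\,\mathbf 1_{\{|x|<R\}}\quad\text{in } L^1\text{ for every } R>0 .$$

By Lemma 2 (c) the potential energies $\mathcal H-E_{\rm kin}$ of these truncations converge.

For spherically symmetric densities the kernel $1/|x-y|$ can be replaced by $1/\max(|x|,|y|)$. Hence the truncation changes the potential energy of an element of $\mathcal F$ by at most $M(M+M_c)/R$. The potential energies of the $f_j$ therefore converge to that of $\bar f$. Since $E_{\rm kin}$ is lower semicontinuous, $\bar f$ is a minimizer.

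Now let $\Psi:=U_{\bar f}-M_c/|x|$ and $f_0:=g^\Psi\in\mathcal F$. By (2.5) and Lemma 3 with $g_0=g$,

$$0\le\mathcal H(f_0)-\mathcal H(\bar f)\le-D(f_0-\bar f).$$

Thus $U_{f_0}=U_{\bar f}$, and $f_0$ is a nonincreasing function of its own particle energy. $\square$

## 4 The minimizing property of the steady states

In this section $f_0$ is an arbitrary monotone steady state. We put

$$M:=\|f_0\|_1,\qquad\theta:=\frac{M_c}{3M},\qquad s_h:=|\{f_0>h\}|\ \text{ for } h>0,$$

$$\omega(\epsilon):=\int_0^\infty\min\Big\{s_h,\ \frac{\epsilon\,s_h^{5/3}}{M_c^2}\Big\}\,dh .$$

Since $\int_0^\infty s_h\,dh=M$, we have $\omega(\epsilon)\to0$ as $\epsilon\to0$.

**Theorem 2.** *Let $f,g\in X_+$ with $f\prec g$, and let $\eta\in\mathbb R^3$. Define*

$$N:=M_c+(1+\theta)\max\{M,\|g\|_1\},\qquad\Delta:=\mathcal H(f,0,\eta)-\mathcal H(f_0)+10N^2\|g-f_0\|_{3,1}.$$

*(a) We have*

$$\frac{M_c}2|\eta|^2+\frac\theta{8\pi}\|\nabla U_f-\nabla U_0\|_2^2\le\Delta .$$

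*(b) For every $\epsilon>0$,*

$$\|f-f_0\|_1\le\|g-f_0\|_1+\Big(1+\frac1\theta\Big)\frac\Delta\epsilon+2\omega(\epsilon).$$

*(c) Let $f_j,g_j\in X_+$ with $f_j\prec g_j$. If $g_j\to f_0$ in $X$ and $\limsup\mathcal H(f_j,0,\eta_j)\le\mathcal H(f_0)$, then $f_j\to f_0$ in $X$ and $\eta_j\to0$.*

**Remark.**

(a) The choice $g=f_0$ and a translation give (1.5). By (a) and (b), the minimizers of $\mathcal H(f,\xi,\eta)$ under the constraint $f\prec f_0$ are exactly the translates of $(f_0,0,0)$. In particular, two equimeasurable monotone steady states coincide.

(b) If $f_0$ has finite radius, then $s_h$ is bounded and $I:=\int_0^\infty s_h^{5/3}dh<\infty$. Optimizing in $\epsilon$ gives

$$\|f-f_0\|_1\le\|g-f_0\|_1+M_c^{-1}\sqrt{8(1+1/\theta)\,I\,\Delta}.$$

(c) There are no values of $M$ and $M_c$ for which $M_c/(3M)$ in (1.5) can be replaced by $34M_c/M$. To see this, let $f_0$ be the indicator function of a set $\{E<e\}$. By Theorem 1 such a state exists for all $M$ and $M_c$. Let $R$ be its radius, take $f=f_0$ and $\eta=0$, and let $|\xi|\to\infty$.

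The left-hand side of (1.5) tends to $M_c|U_0(0)|$, while $\frac1{8\pi}\|\nabla U_0-\nabla U_0(\cdot-\xi)\|_2^2$ tends to $2D(f_0)\ge M^2/R$. Since $\rho_0$ is nonincreasing, for $r=|x|<R$ we have

$$\frac{R^2-r^2}{2R^3}\le\frac{e-\Phi_0(r)}{M+M_c}\le\frac1r-\frac1R .$$

As $\rho_0=c_0(e-\Phi_0)_+^{3/2}$, it follows that

$$\frac{R\,|U_0(0)|}M\le\frac{\int_0^1(1/t-1)^{3/2}\,t\,dt}{2^{-3/2}\int_0^1(1-t^2)^{3/2}\,t^2\,dt}=24\sqrt2<34 .$$

We prepare the proof by three lemmas. Write $r=|x|$ and $m_0(r):=\int_{B_r}\rho_0$, so that

$$\Phi_0'(r)=\frac{M_c+m_0(r)}{r^2},\qquad\frac{M_c}r\le-\Phi_0(r)\le\frac{M_c+M}r .\tag{4.1}$$

Let $a:=a_{\Phi_0}$. For $e<0$ define the radius $R(e)$ by $\Phi_0(R(e))=e$.

Levels $h$ with $s_h=0$ are disregarded in what follows. For the other levels, $\{f_0>h\}$ coincides up to a null set with $\{E<e_h\}$, where $e_h:=a^{-1}(s_h)<0$. The spatial density of this water bag is

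$$n_h^0:=c_0(e_h-\Phi_0)_+^{3/2},$$

and $\rho_0=\int_0^\infty n_h^0\,dh$ is a nonincreasing function of $r$.

**Lemma 4.** *(a) For $r,\tau>0$ we have $|m_0(\tau)-m_0(r)|\le3M\,|1-r/\tau|$.*

*(b) For $e<0$ and $s>0$ we have $9M_cR(e)\le a(e)^{2/3}$ and $(a^{-1})'(s)\ge3M_c^2s^{-5/3}$.*

**Proof.** The function $m_0(r)/r^3$ is nonincreasing. Let $\ell:=r/\tau$. If $\ell\le1$, the difference in (a) is at most $M(1-\ell^3)\le3M(1-\ell)$. If $\ell\ge1$, it is at most $M(1-\ell^{-3})\le3M(\ell-1)$.

For (b) let $R=R(e)$. On $B_R$ we have $e-\Phi_0\ge M_c/r-M_c/R$, so that $a(e)\ge c_1(M_cR)^{3/2}$. This is the first estimate. Integration by parts and $r\Phi_0'\ge M_c/R$ on $B_R$ give

$$3a(e)=\frac32c_0\int(e-\Phi_0)_+^{1/2}\,r\Phi_0'\,dx\ge\frac{M_c}R\,a'(e).$$

Hence $0<a'\le a^{5/3}/(3M_c^2)$, which is the second estimate. $\square$

A circular orbit of radius $r$ in the potential $\Phi_0$ has kinetic energy $\frac12r\Phi_0'$. If it is moved to the radius $T$ at fixed angular momentum, this energy is multiplied by $(r/T)^2$. The next lemma compares a water bag with such orbits.

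**Lemma 5.** *Let $e<0$, $R=R(e)$, and $n^0:=c_0(e-\Phi_0)_+^{3/2}$. Let $n\in L^1\cap L^{5/3}(\mathbb R^3)$ be nonnegative, radial, and nonincreasing, with $\int n=\int n^0$. For $0<r<R$ define $T(r)$ by $\int_{B_{T(r)}}n=\int_{B_r}n^0$, and put $\lambda:=r/T(r)$. Then, with $\kappa:=\frac3{10}\big(\frac3{4\pi}\big)^{2/3}$,*

$$\kappa\int n^{5/3}dx\ \ge\ \frac12\int_{B_R} r\Phi_0'\,\lambda^2\,n^0\,dx .\tag{4.2}$$

*For $n=n^0$ equality holds.*

**Proof.** Let $]0,R'[$, with $R'\le\infty$, be the interior of the interval on which $n>0$. On its compact subsets $n$ is bounded above and bounded away from zero. Thus $T$ is an increasing, locally bi-Lipschitz map of $]0,R[$ onto $]0,R'[$, and $n(T)=n^0\lambda^2/T'$ a.e.

The pressure

$$P:=\tfrac23\kappa\,(n^0)^{5/3}=\tfrac25c_0(e-\Phi_0)_+^{5/2}$$

satisfies $P'=-n^0\Phi_0'$. A change of variables gives

$$\kappa\int n^{5/3}dx=\frac32\int_{B_R} P\,\lambda^2(\lambda T')^{-2/3}dx .$$

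By convexity, $z^{-2/3}\ge\frac53-\frac23z$ for $z>0$. Therefore

$$\frac32\lambda^2(\lambda T')^{-2/3}\ \ge\ \frac52\lambda^2-\lambda^3T'=\frac{(r^3\lambda^2)'}{2r^2}.$$

For $0<r_1<r_2<R$ we restrict the nonnegative integrand to $r_1<r<r_2$, insert this estimate, and integrate by parts:

$$\kappa\int n^{5/3}dx\ \ge\ 2\pi\Big[Pr^3\lambda^2\Big]_{r_1}^{r_2}+\frac12\int_{r_1<|x|<r_2}r\Phi_0'\,\lambda^2n^0\,dx .\tag{4.3}$$

The boundary term at $r_2$ is nonnegative. For small $r$, (4.1) and Hölder's inequality yield $P\le Cr^{-5/2}$ and

$$r^{3/2}\le C\int_{B_r}n^0=C\int_{B_T}n\le CT^{6/5}\Big(\int_{B_T}n^{5/3}\Big)^{3/5}.$$

Hence

$$Pr^3\lambda^2\le C\,\frac{r^{5/2}}{T^2}\le C\int_{B_T}n^{5/3}\to0\quad\text{as } r\to0 .$$

Letting $r_1\to0$ and $r_2\to R$ in (4.3) proves (4.2). If $n=n^0$, then $\lambda=T'=1$, the convexity estimate is an equality, and both boundary terms vanish in the limit. $\square$

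A ball of volume $n$ about the origin in velocity space carries the kinetic energy $\kappa n^{5/3}$, and any other set of that volume carries at least as much. The equality case of Lemma 5 and Lemma 4 (b) therefore give

$$E_{\rm kin}(f_0)\ge\int_0^\infty\frac{M_c\,s_h}{2R(e_h)}\,dh\ge\frac92M_c^2\int_0^\infty s_h^{1/3}dh=\frac32M_c^2\|f_0\|_{3,1}.\tag{4.4}$$

Only the finiteness of $M$ was used here, so this justifies Remark (c) after Theorem 1.

We now define

$$d(f):=\iint E\,(f-f_0),\qquad J(f):=d(f)-(1+\theta)D(f-f_0).$$

By (2.5),

$$\mathcal H(f,0,\eta)-\mathcal H(f_0)=\frac{M_c}2|\eta|^2+\theta D(f-f_0)+J(f).\tag{4.5}$$

**Lemma 6.** *If $f\in X_+$ and $f^*=f_0^*$, then $J(f)\ge0$.*

**Proof.** *Step 1: Symmetrization.* Expanding $D(f-f_0)$ we find

$$J(f)=E_{\rm kin}(f)-\int W\rho_f\,dx-(1+\theta)D(f)+\text{const},\qquad W:=\frac{M_c}r+\theta U_0 .$$

Since $W'=(\theta m_0-M_c)/r^2<0$ and $W(\infty)=0$, the function $W$ is positive and decreasing.

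Let $n_h(x):=|\{v\mid f(x,v)>h\}|$. Then

$$\int n_h\,dx=s_h,\qquad\rho_f=\int_0^\infty n_h\,dh,\qquad E_{\rm kin}(f)\ge\kappa\int_0^\infty\!\!\int n_h^{5/3}dx\,dh .$$

Let $\tilde n_h$ be the symmetric decreasing rearrangement of $n_h$ on $\mathbb R^3$. The sets

$$A_h:=\Big\{(x,v)\ \Big|\ \tfrac{4\pi}3|v|^3<\tilde n_h(x)\Big\}$$

have measure $s_h$ and decrease with $h$. Hence $\tilde f:=\int_0^\infty\mathbf 1_{A_h}dh$ satisfies $\tilde f^*=f_0^*$,

$$\rho_{\tilde f}=\int_0^\infty\tilde n_h\,dh,\qquad E_{\rm kin}(\tilde f)=\kappa\int_0^\infty\!\!\int\tilde n_h^{5/3}dx\,dh\le E_{\rm kin}(f).$$

In particular, $\tilde f\in X_+$. The rearrangement inequalities of Hardy–Littlewood and Riesz [17, Thms. 3.4, 3.7] give, for all levels $h$ and $k$,

$$\int Wn_h\le\int W\tilde n_h,\qquad\iint\frac{n_h(x)\,n_k(y)}{|x-y|}\,dx\,dy\le\iint\frac{\tilde n_h(x)\,\tilde n_k(y)}{|x-y|}\,dx\,dy .$$

Integrating over the levels we obtain $J(f)\ge J(\tilde f)$.

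*Step 2: Radial transport.* For a.e. $h$, Lemma 5 applies to the pair $n_h^0,\tilde n_h$ and provides a map $T_h$. On the set of pairs $(h,x)$ consider the measure $d\gamma:=n_h^0(x)\,dx\,dh$, which has mass $M$, and the functions

$$r=|x|,\qquad T=T_h(r),\qquad \lambda=r/T .$$

By construction,

$$\gamma\{r<\tau\}=m_0(\tau),\qquad\gamma\{T<\tau\}=m(\tau):=\int_{B_\tau}\rho_{\tilde f}\,dx .$$

Lemma 5, including its equality case, implies

$$d(\tilde f)\ge\int\Big[\frac12r\Phi_0'(r)(\lambda^2-1)+\Phi_0(T)-\Phi_0(r)\Big]d\gamma .$$

All terms are integrable because $f_0,\tilde f\in X$. By (4.1),

$$\Phi_0(T)-\Phi_0(r)=r\Phi_0'(r)(1-\lambda)+\beta,\qquad\beta:=\int_r^T\frac{m_0(\tau)-m_0(r)}{\tau^2}\,d\tau\ge0 .$$

Therefore

$$d(\tilde f)\ge\int\Big[\frac12r\Phi_0'(r)(\lambda-1)^2+\beta\Big]d\gamma .\tag{4.6}$$

Lemma 4 (a) and the substitution $\ell=r/\tau$ show that

$$\beta\le\frac{3M}{2r}(\lambda-1)^2 .$$

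Since $r\Phi_0'\ge M_c/r$, the first term in (4.6) is at least $\theta\beta$. We conclude that

$$d(\tilde f)\ge(1+\theta)\int\beta\,d\gamma .\tag{4.7}$$

*Step 3: The field energy.* Fix $\tau>0$ and put $\delta:=|m(\tau)-m_0(\tau)|$. One of the sets $\{r<\tau\le T\}$ and $\{T<\tau\le r\}$ has $\gamma$-measure at least $\delta$. Call it $\Omega_\tau$.

On $\Omega_\tau$ the difference $m_0(\tau)-m_0(r)$ has a fixed sign. Since $m_0$ is continuous, $m_0(r)$ maps $\gamma$ to Lebesgue measure on $[0,M]$. Hence the part of $\Omega_\tau$ where $|m_0(\tau)-m_0(r)|\le t$ has measure at most $t$, and

$$\int_{\Omega_\tau}|m_0(\tau)-m_0(r)|\,d\gamma\ge\int_0^\delta(\delta-t)\,dt=\frac{\delta^2}2 .$$

On $\Omega_\tau$ the number $\tau$ lies between $r$ and $T$. Dividing by $\tau^2$ and integrating in $\tau$, we thus find by Fubini's theorem that

$$\int\beta\,d\gamma\ge\frac12\int_0^\infty\frac{(m(\tau)-m_0(\tau))^2}{\tau^2}\,d\tau=D(\tilde f-f_0).$$

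Together with (4.7) this gives $J(\tilde f)\ge0$. $\square$

**Proof of Theorem 2.** We abbreviate $\delta:=\|g-f_0\|_{3,1}$.

To prove (a), let

$$\Psi:=\Phi_0+(1+\theta)(U_f-U_0)=(1+\theta)U_f-\frac{M_c}r-\theta U_0 .$$

Since $0\le-\theta U_0\le M_c/(3r)$,

$$(1+\theta)U_f-\frac{M_c}r\le\Psi\le-\frac{2M_c}{3r}.$$

So Lemma 3 applies with $\nu=(1+\theta)\rho_f\,dx+M_c\delta_0$, which has mass at most $N$. Let $f_1:=f_0^\Psi$. We expand the quadratic functional $J$ about $f$ and use Lemmas 3 and 6:

$$J(f)=J(f_1)+\iint E_\Psi\,(f-f_1)+(1+\theta)D(f-f_1)\ge-10N^2\delta .$$

By (4.5) this proves (a). From (2.5) and (a) we also obtain

$$d(f)+10N^2\delta\le\Delta+D(f-f_0)\le(1+1/\theta)\,\Delta .\tag{4.8}$$

To prove (b), let $\zeta:=-\operatorname{sign}(f-f_0)$ and $w:=(E+\epsilon\zeta)_-$. By Lemma 1 (a), $w^*(s)\le10N^2s^{-2/3}+\epsilon$. Thus (2.2) gives

$$\iint(E+\epsilon\zeta)f\ \ge\ -\int_0^\infty\!\!\int_0^{s_h}w^*(s)\,ds\,dh-10N^2\delta-\epsilon\|g-f_0\|_1 .\tag{4.9}$$

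Fix $h$, and write $s=s_h$, $e=e_h$, and $B:=\{E<e\}$. By (2.1), $-\int_0^sw^*$ is the infimum of $\iint_A(E+\epsilon\zeta)$ over all sets with $|A|\le s=|B|$. For such a set, since $e<0$,

$$\iint_A(E+\epsilon\zeta)-\iint_B(E+\epsilon\zeta)\ \ge\ \iint_{A\setminus B}\big(|E-e|-\epsilon\big)+\iint_{B\setminus A}\big(|E-e|-\epsilon\big).$$

Consider either set on the right, and let $\sigma\le s$ be its measure. By Lemma 4 (b), $(a^{-1})'\ge\frac12M_c^2s^{-5/3}$ on $]0,2s]$. The integral over the set is smallest if the set is an energy shell adjacent to the level $e$. It is therefore at least

$$\int_0^\sigma|a^{-1}(s\pm t)-a^{-1}(s)|\,dt-\epsilon\sigma\ \ge\ \frac{M_c^2\sigma^2}{4s^{5/3}}-\epsilon\sigma\ \ge\ -\epsilon\min\Big\{s,\frac{\epsilon s^{5/3}}{M_c^2}\Big\}.$$

Integrating in $h$ shows that the first term on the right of (4.9) is at least $\iint(E+\epsilon\zeta)f_0-2\epsilon\,\omega(\epsilon)$. Hence

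$$d(f)-\epsilon\|f-f_0\|_1\ge-2\epsilon\,\omega(\epsilon)-10N^2\delta-\epsilon\|g-f_0\|_1 ,$$

and (b) follows from (4.8).

In the situation of (c) we have $\Delta_j\to0$. So $\eta_j\to0$ by (a), and $\|f_j-f_0\|_1\to0$ by (b). By (2.1),

$$\int_0^s(f_j-f_0)^*\le\int_0^s\big(2f_0^*+(g_j-f_0)^*\big).$$

As in (2.3) we conclude that for every $t>0$,

$$\|f_j-f_0\|_{3,1}\le2\int_0^ts^{-2/3}f_0^*\,ds+\|g_j-f_0\|_{3,1}+t^{-2/3}\|f_j-f_0\|_1 .$$

Thus $\|f_j-f_0\|_{3,1}\to0$.

By (2.4) the kinetic energies are bounded, so $U_{f_j}\to U_0$ uniformly by Lemma 1 (b). The potential energies therefore converge, and $\limsup E_{\rm kin}(f_j)\le E_{\rm kin}(f_0)$. Finally,

$$\iint|v|^2|f_j-f_0|=\iint|v|^2(f_j-f_0)+2\iint|v|^2(f_0-f_j)_+ ,$$

and the last integral tends to zero by dominated convergence. Hence $f_j\to f_0$ in $X$. $\square$

## 5 Dynamical stability

We must first say how (1.3) is to be understood. Since $\rho_0\ge c|x|^{-3/2}$ near the origin, the integral for the force on the black hole does not converge absolutely even in the steady state. For regular solutions one can multiply (1.1) by $v$ and integrate. The forces between the stars then cancel, and Newton's law in (1.3) becomes equivalent to conservation of the total momentum. We use this form, which makes sense on $X$.

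**Definition.** An *admissible solution* with data $(\mathring f,\mathring\xi,\mathring\eta)\in X_+\times\mathbb R^6$ consists of a map $f:[0,\infty[\,\to X_+$, weakly continuous in $L^1$, and a curve $\xi\in C^1([0,\infty[;\mathbb R^3)$ with $\xi(0)=\mathring\xi$. With $\eta:=\dot\xi$, the following must hold for all $t\ge0$.

(i) For all $\psi\in C_c^\infty(\mathbb R^6)$,

$$\iint\psi f(t)=\iint\psi\mathring f+\int_0^t\!\!\iint(v\cdot\partial_x\psi-\partial_x\Phi\cdot\partial_v\psi)\,f .$$

(ii) $M_c\eta(t)+\iint vf(t)=M_c\mathring\eta+\iint v\mathring f$.

(iii) $f(t)\prec\mathring f$ and $\mathcal H(f(t),\xi(t),\eta(t))\le\mathcal H(\mathring f,\mathring\xi,\mathring\eta)$.

The test functions need not vanish at the black hole. The integral in (i) converges absolutely by (iii), (2.4), and Lemma 2 (a). Condition (iii) holds in particular for any solution which conserves the energy and is transported by a measure preserving flow. We show in Section 6 that admissible solutions exist for all data.

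Let $S_\xi f(x,v):=f(x+\xi,v)$.

**Theorem 3.** *Let $M_c>0$, and let $f_0$ be a monotone steady state of mass $M$.*

*(a) For each $\epsilon>0$ one can find $\delta>0$ such that all admissible solutions with*

$$\|S_{\mathring\xi}\mathring f-f_0\|_X+|\mathring\eta|<\delta$$

*satisfy*

$$\|S_{\xi(t)}f(t)-f_0\|_X+|\eta(t)|<\epsilon,\qquad t\ge0 .$$

*(b) For data of any size put $g:=S_{\mathring\xi}\mathring f$, let $N$ be as in Theorem 2, and define*

$$\mathring\Delta:=\mathcal H(\mathring f,\mathring\xi,\mathring\eta)-\mathcal H(f_0)+10N^2\|g-f_0\|_{3,1}.$$

*Then every admissible solution satisfies, for all $t\ge0$,*

$$\frac{M_c}2|\eta(t)|^2+\frac{M_c}{24\pi M}\|\nabla U_{f(t)}-\nabla U_0(\cdot-\xi(t))\|_2^2\le\mathring\Delta ,$$

$$\|S_{\xi(t)}f(t)-f_0\|_1\le\|g-f_0\|_1+\inf_{\epsilon>0}\Big[\Big(1+\frac{3M}{M_c}\Big)\frac{\mathring\Delta}\epsilon+2\omega(\epsilon)\Big].$$

**Remark.**

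(a) The perturbation may change the mass and all Casimir functionals. It may also displace the black hole from the center, since $\xi\mapsto S_\xi f_0$ is continuous in $X$ by (2.3). Some shift is needed in the conclusion, because the whole system can drift with a small constant velocity.

(b) Suppose that the black hole receives a kick, so that $\mathring f=f_0$, $\mathring\xi=0$, and $\mathring\eta$ is arbitrary. Then

$$\frac1{8\pi}\|\nabla U_{f(t)}-\nabla U_0(\cdot-\xi(t))\|_2^2\le\frac32M\big(|\mathring\eta|^2-|\eta(t)|^2\big),\qquad t\ge0 .$$

The constant involves neither $M_c$ nor $\phi$. In particular, the black hole never exceeds its initial speed.

(c) For $\mathring\eta=0$ in the previous remark, Theorems 3 (b) and 4 show that $(f_0,0,0)$ is a time-independent admissible solution, and that it is the only admissible solution with these data.

(d) The proof uses only (iii). It therefore also applies if the point mass is held fixed at the origin, as in [22].

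**Proof of Theorem 3.** By (iii) and translation invariance,

$$S_{\xi(t)}f(t)\prec g,\qquad\mathcal H(S_{\xi(t)}f(t),0,\eta(t))\le\mathcal H(g,0,\mathring\eta),\tag{5.1}$$

where $g=S_{\mathring\xi}\mathring f$. Part (b) now follows from Theorem 2 (a) and (b).

If (a) failed, we could find $\epsilon>0$, admissible solutions $(f_j,\xi_j,\eta_j)$, and times $t_j$ such that

$$g_j:=S_{\xi_j(0)}f_j(0)\to f_0\ \text{ in } X,\qquad\eta_j(0)\to0,$$

but

$$\|S_{\xi_j(t_j)}f_j(t_j)-f_0\|_X+|\eta_j(t_j)|\ge\epsilon .$$

By continuity, $\mathcal H(g_j,0,\eta_j(0))\to\mathcal H(f_0)$. In view of (5.1), this contradicts Theorem 2 (c). $\square$

## 6 Global weak solutions

Global weak solutions with an attractive point mass were obtained in [7]. We give a construction for data in $X_+$ which yields the properties used above.

**Theorem 4.** *All data $(\mathring f,\mathring\xi,\mathring\eta)\in X_+\times\mathbb R^6$ launch an admissible solution, and it can be chosen such that $\|f(t)\|_1=\|\mathring f\|_1$ for all $t\ge0$.*

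**Proof.** For $0<\epsilon\le1$ replace the kernel $1/|x|$ in (1.1)–(1.3) by $G_\epsilon$. Since $\nabla G_\epsilon(0)=0$, the resulting system is the Vlasov equation for the finite measure

$$f\,dx\,dv+M_c\delta_{(\xi,\eta)},$$

with a smooth interaction potential whose derivatives are bounded. For such an equation every finite measure launches a unique global solution, which is transported by its characteristic flow [4, 8]. We denote this solution by $(f^\epsilon,\xi^\epsilon,\eta^\epsilon)$.

The flow preserves Lebesgue measure, so $f^\epsilon(t)^*=\mathring f^*$. The total momentum is conserved, and so is the energy $\mathcal H_\epsilon$ obtained from $\mathcal H$ by the same change of kernel. Since $G_\epsilon\le G_0$, we have $\mathcal H\le\mathcal H_\epsilon$. By (2.4), $E_{\rm kin}(f^\epsilon(t))$ and $|\eta^\epsilon(t)|$ are bounded uniformly in $t$ and $\epsilon$. Thus all the $f^\epsilon(t)$ lie in one set $\mathcal K$ as in Lemma 2.

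The distance traveled by the stars up to time $t$, integrated against $\mathring f$, equals $\int_0^t\iint|v|f^\epsilon\le Ct$. Hence

$$\iint_{|x|>2R}f^\epsilon(t)\le\iint_{|x|>R}\mathring f+\frac{Ct}R .$$

By Lemma 2 (b), the functions $f^\epsilon(t)$ with $t$ in a bounded interval lie in a weakly compact subset of $L^1$.

Let $\psi\in C_c^\infty(\mathbb R^6)$, and take $\chi=\partial_v\psi$ in the definition of $V$. Then

$$\frac d{dt}\iint\psi f^\epsilon=\iint v\cdot\partial_x\psi\,f^\epsilon+\int V_{f^\epsilon}^\epsilon\,\rho_{f^\epsilon}\,dy+M_cV_{f^\epsilon}^\epsilon(\xi^\epsilon).\tag{6.1}$$

By Lemma 2 (a) the right-hand side is bounded uniformly in $t$ and $\epsilon$. The Arzelà–Ascoli theorem and a diagonal argument yield a sequence $\epsilon\to0$ along which

$$f^\epsilon(t)\rightharpoonup f(t)\quad\text{in } L^1\text{ for every } t\ge0 .$$

The limit is weakly continuous in $t$, has mass $\|\mathring f\|_1$, and satisfies $f(t)\prec\mathring f$.

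Because the kinetic energy is bounded, $\iint vf^\epsilon(t)\to\iint vf(t)$, and the limit is continuous in $t$. By conservation of momentum, $\eta^\epsilon$ converges pointwise and boundedly to the continuous function $\eta$ defined by (ii). Consequently

$$\xi^\epsilon(t)\to\xi(t):=\mathring\xi+\int_0^t\eta .$$

By Lemma 2 (c), the right-hand side of (6.1) converges for each $t$ to the corresponding expression with $\epsilon=0$. Dominated convergence in $t$ gives (i).

By the same lemma the potential energies converge for each $t$, while the kinetic energy is weakly lower semicontinuous. Therefore

$$\mathcal H(f(t),\xi(t),\eta(t))\le\lim_{\epsilon\to0}\mathcal H_\epsilon(\mathring f,\mathring\xi,\mathring\eta)=\mathcal H(\mathring f,\mathring\xi,\mathring\eta),$$

and (iii) holds. $\square$

We do not claim that admissible solutions are unique for general data. Theorem 3 holds for all of them.
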